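\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{organization}{Organization}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
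\newcommand{\pt}{\mathrm{pt}}
\newcommand{\even}{\mathrm{even}}
\DeclareMathOperator{\HR}{HR}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Hodge index theorem and log-concavity for Hamiltonian torus actions]{Hodge index theorem and log-concavity for Hamiltonian torus actions on monotone symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a closed monotone symplectic manifold with a Hamiltonian torus action. Assume that one extremal fixed point is isolated; the other fixed components may be arbitrary. We show that $M$ satisfies the Hodge index theorem, hence the hard Lefschetz property in degree two, and that the Duistermaat--Heckman function is log-concave. If the fixed components are detected by classes of degree two, the hard Lefschetz property and the Hodge--Riemann relations hold in all even degrees.
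\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{secIntro}

Let a compact torus $T$ act on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$ with moment map $\Phi$. When $\omega$ is K\"ahler, Hodge theory constrains both the ring $H^*(M;\R)$ and the volumes of the reduced spaces. This paper is about how much of this survives without a complex structure.

For $a\in H^2(M;\R)$ and $l\le n$, consider the \emph{Hodge--Riemann bilinear form}
\[
\HR_l(\alpha,\gamma)=\int_M\alpha\gamma\,a^{n-l},\qquad \alpha,\gamma\in H^l(M;\R).
\]
The class $a$ has the \emph{hard Lefschetz property} in degree $l$ if $\HR_l$ is non-degenerate. Call $\alpha\in H^l(M;\R)$ \emph{primitive} if $\alpha a^{n-l+1}=0$. We say that $a$ satisfies the \emph{Hodge--Riemann relation} in degree $2j$ if $(-1)^j\HR_{2j}$ is positive definite on primitive classes. This implies the hard Lefschetz property in that degree, and for $j=1$ it is the \emph{Hodge index theorem}.

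Two questions have guided the subject. The first is due to Karshon and Tolman, and the second to Ginzburg and Knutson.

\begin{question}[\cite{JHKLM}]\label{qHL}
Suppose that the fixed points are isolated. Does $[\omega]$ have the hard Lefschetz property? Are the even Betti numbers of $M$ unimodal?
\end{question}

\begin{question}[see \cite{Ka,Lin}]\label{qLC}
Is the Duistermaat--Heckman function, that is, the density of $\Phi_*(\omega^n/n!)$, log-concave?
\end{question}

Cho and Kim proved the hard Lefschetz property for six-dimensional GKM manifolds with an index increasing graph \cite{CK4} and for self-indexing moment maps \cite{CK3}. Unimodality is known in dimension eight \cite{CK2}, in dimension ten \cite{Cho3}, and for index increasing moment maps \cite{Cho2}. These results assume that every fixed point is isolated. Question \ref{qLC} has a positive answer in the K\"ahler case \cite{Gr,Ok}, in complexity one \cite{CK1}, and in complexity two when the reduced spaces have $b^+=1$ \cite{Lin}. For actions with large fixed components both properties can fail already in dimension six. See \cite{Ka,Lin} for log-concavity, and \cite{Cho1} for the hard Lefschetz property in degree two.

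We work with \emph{monotone} manifolds, those with $c_1(M)=\lambda[\omega]$ for some $\lambda>0$. Such manifolds need not be K\"ahler \cite{FP}. We say that an action has an \emph{isolated extremum} if the moment map of some circle in $T$ attains its minimum at a single point. Thus we ask for one isolated fixed point, and we put no bound on the dimension or on the complexity. Let $\cL\subset H^*(M;\R)$ be the subalgebra generated by $H^2(M;\R)$.

\begin{theorem}\label{thmIndex}
Let $(M,\omega)$ be a closed monotone symplectic manifold of dimension $2n\ge4$ with a Hamiltonian circle action having an isolated extremum. Let $a$ be the class of any symplectic form, invariant or not, that is deformation equivalent to $\omega$.
\begin{enumerate}
\item The Hodge index theorem holds for $a$. In particular, $a^{n-2}:H^2(M;\R)\to H^{2n-2}(M;\R)$ is an isomorphism.
\item Every primitive class $\alpha\in\cL^{2j}$ with $2j\le n$ satisfies $(-1)^j\int_M\alpha^2a^{n-2j}\ge0$. Equality forces $\int_M\alpha\gamma=0$ for all $\gamma\in\cL$.
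\end{enumerate}
\end{theorem}

It follows that $b_2\le b_{2j}$ for $1\le j\le n-1$. In particular the even Betti numbers are unimodal when $2n\le10$. The next theorem answers Question \ref{qLC} for our class of actions, with the sharp Brunn--Minkowski exponent.

\begin{theorem}\label{thmDH}
Let a torus $T$ of dimension $r<n$ act effectively on a closed monotone symplectic manifold $(M^{2n},\omega)$ with moment map $\Phi$ and with an isolated extremum.
\begin{enumerate}
\item If $f$ is the Duistermaat--Heckman function, then $f^{1/(n-r)}$ is concave on the interior of $\Phi(M)$. In particular, $f$ is log-concave.
\item If $n-r\ge2$ and $(M_t,\omega_t)$ is the reduced space at a regular value, then $\int_{M_t}\alpha^2\omega_t^{\,n-r-2}\le0$ for every primitive $\alpha\in H^2(M_t;\R)$.
\end{enumerate}
\end{theorem}

To reach all even degrees we need a condition on the other fixed components. We say that the fixed set of a circle action is \emph{detected in degree two} if
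\begin{itemize}
\item for each fixed component $F$, the algebra $H^{\even}(F;\R)$ is generated by the image of $H^2(M;\R)$, and
\item for any two fixed components, some class in $H^2_{S^1}(M;\R)$ takes different values at their points.
\end{itemize}

\begin{theorem}\label{thmFull}
In the setting of Theorem \ref{thmIndex}, suppose that the fixed set is detected in degree two. Then $a$ satisfies the hard Lefschetz property and the Hodge--Riemann relations in all even degrees, and the even Betti numbers of $M$ are unimodal.
\end{theorem}

\begin{example}
The fixed set is detected in degree two if the fixed components are points, surfaces of any genus or complex projective spaces, and lie on distinct levels of $\Phi$. By localization, it is also detected in degree two whenever $H^{\even}(M;\R)$ is generated by $H^2(M;\R)$.

If $b_2(M)=1$, then monotonicity is automatic. Indeed, $c_1(M)=\lambda[\omega]$ for some real $\lambda$, and comparing the sums of the weights at the minimum and at the maximum of a circle action gives $\lambda>0$. In this case the theorems hold with no assumption on $c_1(M)$.
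\end{example}

We do not settle Question \ref{qHL} for general symplectic forms, since monotonicity is used in an essential way.

The proof runs as follows. Equivariant quantum cohomology, with its connection and its shift operator, is a holonomic $\cD$-module on an algebraic torus. The isolated extremum singles out one simple subquotient. We show that this subquotient sees the unit, the point class and all of $H^2(M)$. Mochizuki's theory of harmonic bundles \cite{Mo1,Mo2,Mo3} then supplies a polarization, which takes the place of the K\"ahler metric.

Several ingredients come from elsewhere. Shift operators originate in \cite{Se,OP}, and we use their symplectic construction \cite{LJ,GMP}. Reading equivariant quantum cohomology as a $\cD$-module on the dual torus is an idea of Teleman \cite{Te}, developed by Iritani \cite{Ir}. The expectation that the quantum connection carries a Hodge structure is formulated in \cite{KKP}, and $\cD$-module methods were applied to monotone manifolds in \cite{PS}. The passage from the Hodge index theorem to log-concavity goes back to Graham \cite{Gr}.

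\begin{organization}
Section \ref{secEq} recalls equivariant cohomology and proves a non-vanishing lemma in degree two. Section \ref{secQ} describes the quantum connection and its subconnections. In Section \ref{secHR} we state two propositions about the distinguished subquotient and deduce Theorem \ref{thmIndex}. Section \ref{secBundles} derives Theorems \ref{thmDH} and \ref{thmFull} by passing to bundles over projective spaces. The two propositions are proved in Section \ref{secProofs}.
\end{organization}

\section{Equivariant cohomology}\label{secEq}

In Sections \ref{secEq}, \ref{secQ}, \ref{secHR} and \ref{secProofs}, $(M,\omega)$ is as in Theorem \ref{thmIndex}. We rescale $\omega$ so that $c:=c_1(M)=[\omega]$. The moment map $\Phi$ attains its minimum only at $p_0$, and $\Phi(p_0)=0$. Cohomology has complex coefficients unless stated otherwise.

\subsection{Localization}
Write $H^*(BS^1)=\C[u]$ and put
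\[
H=H^{\even}(M),\qquad A=H^{\even}_{S^1}(M),\qquad K=\C(u),\qquad A_K=A\otimes_{\C[u]}K .
\]
Let $A_{(u)}\subset A_K$ be the localization of $A$ at the prime ideal $(u)\subset\C[u]$. For a fixed component $F$, let $\nu_F$ be the normal bundle and $\nu_F^-$ its negative part with respect to $\Phi$. We denote equivariant Euler classes by $e(\cdot)$.

\begin{theorem}[\cite{Ki,AB}]\label{thmLoc}
The $\C[u]$-module $A$ is free, and $A/uA=H$. Restriction to the fixed set gives an isomorphism $A_K\cong\bigoplus_FH^{\even}(F)\otimes K$, and
\[
\int_Mx=\sum_F\int_F\frac{x|_F}{e(\nu_F)} .
\]
If $x\in A$ vanishes on all fixed components below the level of $F$, then $x|_F$ is a multiple of $e(\nu_F^-)$.
\end{theorem}

Let $\ev:A_K\to K$ be the restriction to $p_0$. Let $\rk:H\to\C$ be the projection to $H^0(M)$, and let $\pt\in H^{2n}(M)$ be the point class. Each $a\in H^2(M)$ has a unique lift $\tilde a\in H^2_{S^1}(M)$ with $\ev(\tilde a)=0$. In a basis of $A_K$ made of homogeneous classes on the fixed components, all multiplications by $\tilde a$ are triangular, with diagonal entries in $\C u$. The class $\tilde c$ is the equivariant symplectic class, and we choose the sign of $u$ so that
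\begin{equation}\label{eqc}
\tilde c|_F=[\omega]|_F+\Phi(F)u .
\end{equation}
Note that $\Phi(F)>0$ for $F\ne\{p_0\}$.

\subsection{Classes of degree two}

\begin{lemma}\label{lemDegTwo}
If $\alpha\in H^2(M;\R)$ is non-zero, then $\int_M\tilde\alpha^2\tilde c^{\,k}\ne0$ for some $k\ge0$.
\end{lemma}

\begin{proof}
Suppose not. Then $\int_M\tilde\alpha^2P(\tilde c)=0$ for every polynomial $P$ over $K$. Let $t$ be the lowest level containing a fixed component on which $\tilde\alpha$ is non-zero. For each $d\ge0$, by \eqref{eqc} and the Chinese remainder theorem, we can choose $P$ so that $P(\tilde c)$ restricts to $[\omega]^d$ on the components at level $t$ and to zero on all the others. Hence
\begin{equation}\label{eqLevel}
\sum_{\Phi(F)=t}\int_F\frac{[\omega]^d\,\tilde\alpha^2}{e(\nu_F)}=0 .
\end{equation}
The only fixed component of index zero is $p_0$, and $t>0$. By Theorem \ref{thmLoc}, for each $F$ at level $t$ we have $\tilde\alpha|_F=r_F\,e(\nu_F^-)$ with $r_F\in\R$, where $r_F=0$ unless $\nu^-_F$ is a line bundle.

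Let $2d$ be the largest dimension of a component with $r_F\ne0$. Only components of this dimension contribute to \eqref{eqLevel}. Each contributes
\[
r_F^2\cdot\frac{w_1}{w_2\cdots w_{n-d}}\cdot u^{d+2-n}\int_F\omega^d,
\]
where $w_1$ is the weight on $\nu_F^-$ and $w_2,\dots,w_{n-d}$ are the other normal weights. These terms all have the same sign, and one of them is non-zero. This contradicts \eqref{eqLevel}.
\end{proof}

\section{The quantum connection of a monotone Hamiltonian manifold}\label{secQ}

\subsection{Quantum product and shift operator}
Since $\Phi$ has an isolated minimum, $M$ is simply connected \cite{Li}. Let $\Gamma$ be $H_2(M;\Z)$ modulo torsion. Let $R=\C[\Gamma]$, with basis $Q^\beta$, and put $\TT=\operatorname{Spec}R$ and $\cM=A\otimes R$. The equivariant small quantum product
\[
x\star y=xy+\sum_{\beta\ne0}(x\star_\beta y)\,Q^\beta
\]
makes $\cM$ a commutative algebra over $\C[u]\otimes R$. It is graded by $\deg Q^\beta=2c\cdot\beta$, it satisfies $\int_M(x\star y)z=\int_Mx(y\star z)$, and it reduces modulo $u$ to the ordinary small quantum product \cite{MS,LJ}. By monotonicity, only finitely many classes $\beta\neq0$ occur, and each has $c\cdot\beta>0$.

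For $a\in H^2(M)$, define $\partial_aQ^\beta=(a\cdot\beta)Q^\beta$ and
\[
\nabla_a=\partial_a+\tilde a\star{}:\cM\to\cM .
\]

\begin{theorem}[{\cite{LJ}; see also \cite{GMP}}]\label{thmShift}
The operators $\nabla_a$ commute. There is an $R$-linear bijection $\Sh:\cM\to\cM$ which commutes with every $\nabla_a$ and satisfies $\Sh\circ u=(u+1)\circ\Sh$.
\end{theorem}

Here $\Sh$ is the shift operator of the circle action or of its inverse, normalized by the constant section at $p_0$, with the loop rotation parameter set equal to $1$. The inverse of $\Sh$ is the shift operator of the reversed action. No completion of $R$ is needed, because the shift operators are homogeneous and $M$ is monotone.

The quotient $\cH=\cM/u\cM$ is the ordinary quantum connection, an algebraic flat bundle on $\TT$. Define
\[
\cK=\cK(M)=\{a\in H^2(M;\R)\mid a\cdot\beta>0\text{ for all $\beta\ne0$ occurring in the ordinary quantum product}\}.
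\]
This is an open convex cone containing $c$. If a symplectic form tames an almost complex structure that is also tamed by $\omega$, then its class lies in $\cK$, because a non-zero invariant gives a holomorphic curve. By the deformation invariance of Gromov--Witten invariants \cite{FO}, $\cK$ also contains the class of every symplectic form deformation equivalent to $\omega$.

\subsection{Formal solutions}
Fix an injective homomorphism $\ell:\Gamma\to\R$ that is positive on the classes occurring in $\star$. Let $\F$ be the field of series $\sum f_\beta Q^\beta$, with $f_\beta\in K$, having only finitely many terms with $\ell(\beta)$ below any given bound.

There is a unique series $\Psi=\mathrm{id}+\sum\Psi_\beta Q^\beta$, where $\Psi_\beta\in\operatorname{End}_K(A_K)$ and $\beta$ runs over non-empty sums of classes occurring in $\star$, such that
\begin{equation}\label{eqPsi}
\nabla_a\circ\Psi=\Psi\circ(\partial_a+\tilde a)\qquad\text{for all }a\in H^2(M).
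\end{equation}
Indeed, the equation for $a=c$ determines the $\Psi_\beta$ recursively, because $c\cdot\beta+\ad\tilde c$ is invertible. For general $a$, write $\Psi^{-1}\nabla_a\Psi=\partial_a+\tilde a+\sum Y_\beta Q^\beta$. This operator commutes with $\partial_c+\tilde c$, so $(c\cdot\beta+\ad\tilde c)Y_\beta=0$ and $Y_\beta=0$.

Since $\ad\tilde c$ is nilpotent modulo $u$, the coefficients of $\Psi$ and $\Psi^{-1}$ preserve $A_{(u)}$. The reduction $\Psi^0$ of $\Psi$ modulo $u$ is the corresponding series for $\cH$. It involves only sums of classes occurring in the ordinary quantum product.

Let $\iota$ be the involution of $\cM$ that acts by $(-1)^j$ in total degree $2j$. In particular $\iota(u)=-u$. Define a perfect pairing by
\[
(s,t)=\int_Ms\cdot\iota(t).
\]
Since $\iota(\tilde a\star t)=-\tilde a\star\iota(t)$, we have $\partial_a(s,t)=(\nabla_as,t)+(s,\nabla_at)$. The form $G(x,y)=(\Psi x,\Psi y)$ on $A_K$ therefore satisfies $\partial_aG(x,y)=G(\tilde ax,y)+G(x,\tilde ay)$. The operator on the right has its eigenvalues in $\C u$, so $G$ has no term $Q^\beta$ with $\beta\ne0$. Hence $\Psi$ preserves the pairing.

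\subsection{Subconnections}
A \emph{subconnection} of $\cM$ is a $\C[u]\otimes R$-submodule $\cN$, stable under all $\nabla_a$, such that $\cM/\cN$ has no $\C[u]$-torsion. In that case $(\cM/\cN)\otimes_{\C[u]}K$ is a coherent module with a connection, so it is locally free. Thus $\cN$ is determined by its span $\cN_\F$ over $\F$. The orthogonal complement $\cN^\perp$ is again a subconnection.

\begin{lemma}\label{lemLimit}
For each subconnection $\cN$ there is a unique $K$-subspace $E(\cN)\subset A_K$ with $\cN_\F=\Psi(E(\cN)\otimes_K\F)$. It is stable under multiplication by all $\tilde a$, and $E(\cN^\perp)=E(\cN)^\perp$.
\end{lemma}

\begin{proof}
The subspace $\Psi^{-1}\cN_\F$ is stable under the operators $\partial_a+\tilde a$. Its Pl\"ucker vector $\xi$ therefore satisfies $(\partial_a+\tilde a)\xi=\lambda_a\xi$ with $\lambda_a\in\F$, where $\tilde a$ acts on the exterior power as a derivation. Use a basis in which all $\tilde a$ are triangular, and normalize the first non-zero coordinate of $\xi$ to be $1$. Reading off this coordinate gives $\lambda_a\in\C u$.

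The coefficient $\xi_\beta$ of $Q^\beta$ now satisfies $(a\cdot\beta+\tilde a-\lambda_a)\xi_\beta=0$. The eigenvalues of $\tilde a-\lambda_a$ lie in $\C u$, so $\xi_\beta=0$ for $\beta\ne0$. Thus $\Psi^{-1}\cN_\F$ is defined over $K$ and is stable under each $\tilde a$. The last assertion holds because $\Psi$ preserves the pairing.
\end{proof}

Put $B(\cN)=E(\cN)\cap A_{(u)}$, and let $V(\cN)\subset H$ be its reduction modulo $u$. This space is stable under multiplication by $H^2(M)$. The module $\cN/u\cN$ is a flat subbundle of $\cH$ of rank $\dim V(\cN)$. For $s\in\cN$, the coefficients of $\Psi^{-1}s$ lie in $B(\cN)$. Comparing ranks, we find that
\begin{equation}\label{eqLimit}
\cN/u\cN\ \text{ and }\ \Psi^0V(\cN)\ \text{ have the same span over the field of series in $Q$.}
\end{equation}

\section{Hodge--Riemann bilinear forms}\label{secHR}

\subsection{Semisimple connections and polarizations}
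We use two theorems of Mochizuki. The first is part of Kashiwara's conjecture. Neither theorem requires regular singularities at infinity.

\begin{theorem}[{\cite[Chapter 19]{Mo3}}]\label{thmKash}
The direct image of a semisimple algebraic holonomic $\cD$-module under a projective morphism of smooth quasi-projective varieties has semisimple cohomology modules.
\end{theorem}

Recall that the weight filtration of a nilpotent operator $N$ is the unique increasing filtration $W$ such that $NW_l\subset W_{l-2}$ and $N^l:\gr_l\to\gr_{-l}$ is an isomorphism for all $l\ge0$.

\begin{theorem}[\cite{Mo1,Mo2,Mo3}]\label{thmPol}
Let $\cV$ be a semisimple algebraic flat bundle on $(\C^*)^m$. Suppose that near the origin $\cV$ is meromorphically isomorphic to the trivial bundle with fiber $U$ and connection $d+\sum N_i\,dq_i/q_i$, where the $N_i$ are commuting nilpotent operators. Let $\mathcal C=\{\sum x_iN_i\mid x_1,\dots,x_m>0\}$.
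\begin{enumerate}
\item All $N\in\mathcal C$ have the same weight filtration $W$. Every homogeneous polynomial $P$ of degree $j$ in the $N_i$ is strict, that is, $P(W_l)=P(U)\cap W_{l-2j}$ for all $l$.
\item There is a non-degenerate Hermitian form $h$ on $\gr^WU$ that pairs $\gr_l$ with $\gr_{-l}$ and makes each $N_i$ self-adjoint. For $N\in\mathcal C$ and $l\ge0$, the form $(-1)^{l(l-1)/2}h(x,N^lx)$ is positive definite on $\ker N^{l+1}\cap\gr_l$.
\end{enumerate}
\end{theorem}

Here is how this statement is assembled from the sources. By \cite[Chapter 16]{Mo3}, $\cV$ carries a wild pluri-harmonic metric adapted to its Deligne--Malgrange filtration. Near the origin the resulting harmonic bundle is tame and nilpotent, with trivial parabolic structure. Its limit is a mixed twistor structure with fiber $U$ at $\lambda=1$. The $N_i$ are morphisms of this structure, which gives strictness, and every $N\in\mathcal C$ polarizes it; see \cite{Mo1} and \cite[Theorem 12.22]{Mo2}. The polarization induces $h$ on the graded pieces. For variations of Hodge structure this is the classical theorem of Schmid and Cattani--Kaplan; see \cite{CaK}.

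\subsection{The principal subquotient}
In Section \ref{secProofs} we construct subconnections $\cN''\subset\cN'$ of $\cM$ with the two properties below. Write $V'=V(\cN')$ and $V''=V(\cN'')$.

\begin{proposition}\label{propSS}
The flat bundle $\cV=(\cN'/u\cN')/(\cN''/u\cN'')$ on $\TT$ is semisimple.
\end{proposition}

\begin{proposition}\label{propSees}
The spaces $V'$ and $V''$ have the following properties.
\begin{enumerate}
\item There is $b\in V'$ with $\rk b=1$. Moreover $\rk V''=0$ and $\pt\notin V''$.
\item If $b\in V'$ has $\rk b=1$ and $0\ne\alpha\in H^2(M;\R)$, then $\alpha b\notin V''$.
\item If the fixed set is detected in degree two, then $V'=H$ and $V''=0$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{thmIndex}}\label{ssecProof}
We prove the following stronger statement, which is needed in Section \ref{secBundles}.

\begin{proposition}\label{propMain}
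Every $a\in\cK$ satisfies $\int_Ma^n>0$ and both conclusions of Theorem \ref{thmIndex}. Consequently $a\mapsto\log\int_Ma^n$ is concave on $\cK$.
\end{proposition}

\begin{proof}
Choose integral classes $a_1,\dots,a_m\in\cK$ forming a basis of $H^2(M;\R)$ such that $a$ and $c$ are linear combinations of the $a_i$ with positive coefficients. This is possible because $\cK$ is open and convex. The substitution $Q^\beta=\prod q_i^{a_i\cdot\beta}$ defines a finite covering $(\C^*)^m\to\TT$. By Proposition \ref{propSS}, the pull-back of $\cV$ is semisimple.

The pull-back of $\cH$ is $d+\sum(a_i\star)\,dq_i/q_i$. The operators $a_i\star$ are polynomial in $q$, and at the origin they reduce to the nilpotent cup products with $a_i$. The series $\Psi^0$ is a power series in $q$, and it converges near the origin because the connection has logarithmic poles. By \eqref{eqPsi} and \eqref{eqLimit}, Theorem \ref{thmPol} applies with $U=V'/V''$ and with $N_i$ the cup product with $a_i$.

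Take $b$ as in Proposition \ref{propSees}(1). The functional $\rk$ descends to $U$, and $c^nb$ is a non-zero multiple of $\pt$, which is non-zero in $U$. So on $U$ we have $c^{n+1}=0$ and $\ker c^n=\ker\rk$. Therefore
\[
W_n=U,\qquad W_{n-1}=\ker\rk .
\]
For $\alpha\in\cL^{2j}$ we have $\alpha b\in W_{n-2j}$. Let $[\alpha]\in\gr_{n-2j}$ be its class. Multiply $h$ by $(-1)^{n(n-1)/2}$. Then
\begin{equation}\label{eqPos}
(-1)^jh(x,a^{n-2j}x)>0\qquad\text{for }0\ne x\in\gr_{n-2j}\text{ with }a^{n-2j+1}x=0,
\end{equation}
and the same holds with $c$ in place of $a$.

If $\alpha,\gamma\in\cL$ have complementary degrees, then $\alpha\gamma b=(\int_M\alpha\gamma)\,\pt$. Since real classes of degree two act by self-adjoint operators,
\begin{equation}\label{eqh}
h([\alpha],[\gamma])=\kappa\int_M\alpha\gamma,\qquad\text{where }\kappa=h(b,\pt).
\end{equation}
Applying \eqref{eqPos} to $x=[1]$ and the class $c$ gives $\kappa>0$. Applying it to $x=[1]$ and $a$ then gives $\int_Ma^n>0$.

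Let $\alpha\in\cL^{2j}$ be primitive. Then $a^{n-2j+1}[\alpha]=0$, so \eqref{eqPos} and \eqref{eqh} give
\[
(-1)^j\int_M\alpha^2a^{n-2j}\ge0,
\]
with equality only if $[\alpha]=0$. In that case $\int_M\alpha\gamma=0$ for all $\gamma\in\cL$ by \eqref{eqh}. This proves part (2) of Theorem \ref{thmIndex}.

Now let $j=1$ and suppose that $[\alpha]=0$, that is, $\alpha b\in W_{n-3}$. By strictness, $\alpha b=\alpha b_1$ in $U$ for some $b_1\in W_{n-1}$. Then $\rk(b-b_1)=1$ and $\alpha(b-b_1)=0$ in $U$. Proposition \ref{propSees}(2) forces $\alpha=0$. This proves part (1).

Finally, write a tangent vector at $a$ as $sa+\alpha$ with $\alpha$ primitive. The second derivative of $\log\int_Ma^n$ in this direction is
\[
-ns^2+n(n-1)\frac{\int_M\alpha^2a^{n-2}}{\int_Ma^n}\le0 .\qedhere
\]
\end{proof}

\subsection{Concluding remark}
Monotonicity enters by making the quantum connection algebraic. For a general symplectic form, the connection is only a formal series in the directions of curves with $c_1\le0$, and Theorems \ref{thmKash} and \ref{thmPol} are not available. We do not know whether the hypothesis of an isolated extremum can be removed from Theorems \ref{thmIndex} and \ref{thmDH}.

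\section{Bundles over projective spaces}\label{secBundles}

\subsection{The construction}
Let $T$ act on the monotone manifold $(M,\omega)$ with an isolated extremum, and normalize $[\omega]=c_1(M)$. Fix an invariant $\omega$-compatible almost complex structure $J$. Let $\cP$ be the convex set of pairs $(\sigma,\Phi)$, where $\sigma$ is an invariant symplectic form taming $J$ and $\Phi$ is a moment map for $\sigma$. Our sign convention is $i_\xi\sigma=-d\langle\Phi,\xi\rangle$.

Given a homomorphism $(S^1)^s\to T$ and an integer $k\ge1$, put
\[
X=\big(M\times(S^{2k+1})^s\big)/(S^1)^s .
\]
This is a bundle over $(\C P^k)^s$ with fiber $M$, of dimension $2d$ with $d=n+ks$. Let $\Phi_1,\dots,\Phi_s$ be the components of the induced moment map for $(S^1)^s$. Let $\theta_j$ be the standard connection form on the $j$-th sphere, so that $d\theta_j$ is the Fubini--Study form in which a line has area one. For $(\sigma,\Phi)\in\cP$ and $\rho>\max_j\max_M|\Phi_j|$, the closed form
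\[
\Omega(\sigma,\Phi,\rho)=\sigma+\sum_jd\big((\rho-\Phi_j)\theta_j\big)
\]
descends to $X$. It depends linearly on $(\sigma,\Phi,\rho)$.

\begin{lemma}\label{lemX}
For all large $k$, the manifold $X$ has a monotone symplectic form and a Hamiltonian circle action with an isolated extremum. Every class $[\Omega(\sigma,\Phi,\rho)]$ lies in $\cK(X)$, and
\begin{equation}\label{eqVol}
\int_X\frac{\Omega(\sigma,\Phi,\rho)^d}{d!}=\frac1{(k!)^s}\int_M\prod_j(\rho-\Phi_j)^k\,\frac{\sigma^n}{n!}.
\end{equation}
\end{lemma}

\begin{proof}
Identify $TX$ with $\bigcap_j\ker\theta_j$. On this distribution, $\Omega$ is the direct sum of $\sigma$ and the forms $(\rho-\Phi_j)d\theta_j$. This proves \eqref{eqVol}. It also shows that every $\Omega(\sigma,\Phi,\rho)$ tames the direct sum of $J$ and the standard complex structures.

Choose the moment map $\Phi^0$ of $\omega$ for which the equivariant symplectic class equals the equivariant first Chern class. Then $c_1(X)=[\Omega(\omega,\Phi^0,k+1)]$, and this form is symplectic when $k$ is large. So $X$ is monotone, and all the classes above lie in $\cK(X)$.

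Take a circle in $T$ whose moment map $\Phi_\xi$ has an isolated minimum. Let it also act on each $\C^{k+1}$ with weights $(w_0,\dots,w_k)=(0,2,3,\dots,k+1)$. The induced action on $X$ has moment map
\[
\Phi_\xi+\sum_j(k+1-\Phi^0_j)\sum_lw_l|z_{j,l}|^2,
\]
which attains its minimum at a single point.
\end{proof}

\subsection{Proof of Theorem \ref{thmDH}}
For $(\sigma,\Phi)\in\cP$, let $f_{\sigma,\Phi}$ be the Duistermaat--Heckman function. It is bounded, and it is continuous and positive on the interior of $\Phi(M)$; see \cite{DH,GLS}. Let $\cP_0\subset\cP$ be the set of pairs for which $0$ is an interior point of $\Phi(M)$. We claim that $\log f_{\sigma,\Phi}(0)$ is concave on every segment contained in $\cP_0$.

Write $T=(S^1)^r$. Use the homomorphism $T\times T\to T$, $(g,g')\mapsto gg'^{-1}$, so that $s=2r$ and $\Phi_{r+i}=-\Phi_i$. Fix $\rho$ larger than all $|\Phi_i|$ along the segment. By Proposition \ref{propMain} and Lemma \ref{lemX}, for all large $k$ the function
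\[
(\sigma,\Phi)\longmapsto\int_{[-\rho,\rho]^r}f_{\sigma,\Phi}(t)\prod_{i=1}^r(\rho^2-t_i^2)^k\,dt
\]
is log-concave on the segment. After division by their integrals, the kernels $\prod_i(\rho^2-t_i^2)^k$ form an approximate identity at $t=0$ as $k\to\infty$. A pointwise limit of log-concave functions is log-concave, so the claim follows.

For (1), apply the claim to the pairs $(\lambda\omega,\lambda\Phi-t)$. It shows that $\lambda^{n-r}f(t/\lambda)$ is log-concave on the open cone over the interior of $\Phi(M)$. This function is homogeneous of degree $n-r$ in $(\lambda,t)$, so its $(n-r)$-th root is concave. Now put $\lambda=1$.

For (2), Kirwan surjectivity \cite{Ki} shows that $\alpha$ is induced by an equivariant class of degree two. Represent that class by an invariant closed two-form $\eta$ with moment map $\psi$. For small $\varepsilon$, the pair $(\omega+\varepsilon\eta,\Phi-t+\varepsilon\psi)$ lies in $\cP_0$. By \cite{DH}, its Duistermaat--Heckman function at $0$ is a fixed positive multiple of $\int_{M_t}([\omega_t]+\varepsilon\alpha)^{n-r}$. This function of $\varepsilon$ is log-concave by the claim, and its first derivative at $\varepsilon=0$ vanishes because $\alpha$ is primitive. Hence its second derivative there is non-positive. \qed

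\subsection{Proof of Theorem \ref{thmFull}}
We need the descent lemma of Cattani, Kaplan and Schmid, in the following special case.

\begin{theorem}[{\cite[Lemma 1.16]{CKS}, \cite[Theorem 3.2]{Ca}}]\label{thmDescent}
Let $Z$ be a real Poincar\'e duality algebra concentrated in even degrees, and let $a,v\in Z^2$. Suppose that $a+\tau v$ satisfies the Hodge--Riemann relations in all degrees for every $\tau\ge0$. Then the same is true in $Z/\operatorname{Ann}(v)$, equipped with the functional $x\mapsto\int vx$.
\end{theorem}

Take $T=S^1$ and $s=1$, so that $d=n+k$. Let $v=[d\theta_1]\in H^2(X;\R)$. Then $H_X:=H^{\even}(X)=A/u^{k+1}A$, and $v$ is the image of $\pm u$. Let $\cL_X\subset H_X$ be the complex subalgebra generated by $H^2(X)$.

Since the fixed set is detected in degree two, $A_K$ is generated over $K$ by classes of degree two. The subalgebra of $A$ generated in degree two is thus a graded $\C[u]$-submodule of full rank. It contains $u^\mu A$ for some $\mu$, which does not depend on $k$. Hence
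\[
v^\mu H_X\subset\cL_X .
\]
We take $k$ large compared with $n$ and $\mu$.

Consider the circle action on $X$ from Lemma \ref{lemX}. Its fixed points lie over the coordinate points of $\C P^k$. On the fiber over the $l$-th point it is the $(1-w_l)$-th power of the original action, and $1-w_l\ne0$. The equivariant hyperplane class distinguishes these fibers, and $H^2(X)\to H^2(M)$ is onto. So the fixed set of $X$ is also detected in degree two. By Proposition \ref{propSees}(3), the argument of Section \ref{ssecProof} applies to $X$ with $U=H_X$ and $b=1$. Fix a class in $\cK(X)$, and let $W$ and $h$ be as in that argument.

\medskip\noindent\emph{Step 1: $W$ is the filtration by degree.}
Let $x\in H^{2j}(X)$ with $j\le n$. Then $v^\mu x\in\cL_X$, so $v^\mu x\in W_{d-2j-2\mu}$. By strictness, $x\in W_{d-2j}+\ker v^\mu$. Moreover
\[
\ker v^\mu=v^{k+1-\mu}H_X\subset W_{d-2(k+1-\mu)}\subset W_{d-2j}.
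\]
Hence $x\in W_{d-2j}$. Every class of degree greater than $2n$ is divisible by $v$, so by induction $H^{2j}(X)\subset W_{d-2j}$ for all $j$. Thus the filtration by degree is contained in $W$. For both filtrations the dimensions of the graded pieces are symmetric about zero, so the two coincide. In particular $\gr_{d-2j}=H^{2j}(X)$.

\medskip\noindent\emph{Step 2: $h$ is a multiple of the intersection form.}
Let $x\in H^{2j}(X;\R)$ and $y\in H^{2d-2j}(X;\R)$, where $2j\le d$. Since $k$ is large, $y$ is divisible by $v^{2\mu}$. So $y=v^\mu y'$ with $y'\in\cL_X$ real. By \eqref{eqh},
\[
h(x,y)=h(v^\mu x,y')=\kappa\int_Xxy .
\]
Now \eqref{eqPos} shows that every class in $\cK(X)$ satisfies the Hodge--Riemann relations in all even degrees.

\medskip\noindent\emph{Step 3: descent to $M$.}
For $\tau\ge0$, the class $c_1(X)+\tau v=[\Omega(\omega,\Phi^0,k+1+\tau)]$ lies in $\cK(X)$. Apply Theorem \ref{thmDescent} $k$ times. The resulting algebra is $H^{\even}(X;\R)/\operatorname{Ann}(v^k)=H^{\even}(M;\R)$, with the functional $\int_M$. Hence $c$ satisfies the Hodge--Riemann relations on $M$ in all even degrees.

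Finally, let $a\in\cK(M)$. By Proposition \ref{propSees}(3) and Theorem \ref{thmPol}(1), applied as in Section \ref{ssecProof}, the classes $a$ and $c$ have the same weight filtration on $H$. For $c$ this is the filtration by degree, so $a$ has the hard Lefschetz property in all even degrees. The forms $\HR_{2j}$ are therefore non-degenerate throughout the convex cone $\cK(M)$, and the Hodge--Riemann relations pass from $c$ to $a$ by continuity. \qed

\section{Proof of Propositions \ref{propSS} and \ref{propSees}}\label{secProofs}

We return to the notation of Sections \ref{secEq} and \ref{secQ}.

\subsection{The solution attached to the minimum}
Define
\[
\varphi=\ev\circ\Psi^{-1}:\cM\to\F,\qquad \cZ=\ker\varphi .
\]
Since $\ev(\tilde a)=0$, equation \eqref{eqPsi} gives $\varphi\circ\nabla_a=\partial_a\circ\varphi$. Hence $\cZ$ is a subconnection. Let $\tau$ be the automorphism of $\F$ that replaces $u$ by $u+1$.

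\begin{lemma}\label{lemPhi}
The functional $\varphi$ has the following properties.
\begin{enumerate}
\item For $s\in\cM$, the coefficients of $\varphi(s)$ have no poles on the half-line $u\le0$.
\item There is $g\in K^\times$ such that $\varphi(\Sh s)=\tau(g\,\varphi(s))$ for all $s\in\cM$. In particular, $\Sh\cZ=\cZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\sum\varphi_\beta Q^\beta$ on $A$, so that $\varphi_0=\ev$. For $\beta\ne0$, the equation $\varphi\circ\nabla_c=\partial_c\circ\varphi$ reads
\[
\varphi_\beta\circ(c\cdot\beta-\tilde c)=\sum_{\gamma\ne0}\varphi_{\beta-\gamma}\circ(\tilde c\,\star_\gamma).
\]
By \eqref{eqc}, the determinant of $c\cdot\beta-\tilde c$ is a product of factors $c\cdot\beta-\Phi(F)u$. These are positive for $u\le0$, since $c\cdot\beta>0$ and $\Phi(F)\ge0$. So (1) follows by induction on $c\cdot\beta$.

For (2), put $\varphi'=\tau^{-1}\circ\varphi\circ\Sh$. By Theorem \ref{thmShift}, this map is $\C[u]\otimes R$-linear and satisfies $\varphi'\circ\nabla_a=\partial_a\circ\varphi'$. Write $\varphi'\circ\Psi=\sum\chi_\beta Q^\beta$ on $A_K$. Then $\chi_\beta\circ(a\cdot\beta-\tilde a)=0$ for all $a$. The eigenvalues of $\tilde a$ lie in $\C u$, so $\chi_\beta=0$ for $\beta\ne0$. Also $\chi_0\circ\tilde c=0$. Now $\tilde c$ is invertible on every summand of $A_K$ except the one-dimensional summand belonging to $p_0$. Hence $\chi_0=g\cdot\ev$ for some $g\in K$, and $\varphi'=g\varphi$. Since $\Sh$ is bijective, $g\ne0$.
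\end{proof}

We now define
\[
\cN'=\cZ^\perp,\qquad \cN''=\cN'\cap\cZ .
\]

\begin{lemma}\label{lemSmallest}
The module $\cN'$ is the smallest subconnection of $\cM$ that is not contained in $\cZ$. Consequently $\Sh\cN'=\cN'$ and $\Sh\cN''=\cN''$.
\end{lemma}

\begin{proof}
Let $\delta\in A_K$ be the class equal to $1$ at $p_0$ and to zero on the other fixed components. Then $\delta^\perp=\ker\ev$. By \eqref{eqc}, multiplication by $\delta$ is a polynomial in $\tilde c$ over $K$. So a $\tilde c$-stable subspace of $A_K$ either lies in $\ker\ev$ or contains $\delta$.

A subconnection $\cN$ lies in $\cZ$ exactly when $E(\cN)\subset\ker\ev$. By Lemma \ref{lemLimit},
\[
\cN\not\subset\cZ\iff\delta\in E(\cN)\iff E(\cN^\perp)\subset\ker\ev\iff\cN^\perp\subset\cZ\iff\cN'\subset\cN .
\]
This proves the first assertion. The operator $\Sh$ permutes the subconnections, preserves inclusions and fixes $\cZ$. So it fixes $\cN'$ and $\cN''$.
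\end{proof}

\subsection{Proof of Proposition \ref{propSS}}
Let $x$ be the coordinate on $\C^*$. Let $x$ act on $\cM$ by $\Sh$, and let $x\partial_x$ act by $-u$. By Theorem \ref{thmShift}, these operators, together with $R$ and the $\nabla_a$, make $\cM$ an algebraic $\cD$-module on $\C^*\times\TT$.

This module is holonomic. To see this, choose coordinates on $\TT$, and filter $\cM$ by the degree in $u$ and in the coordinates and their inverses. Each generator of $\cD$ raises this filtration by a bounded amount. The dimensions of its terms grow like a polynomial of degree $1+\dim\TT$, so Bernstein's criterion applies.

By Lemma \ref{lemSmallest}, $\cS=\cN'/\cN''$ is a non-zero subquotient of this $\cD$-module. We claim that $\cS$ is simple. Let $\cN$ be a $\cD$-submodule with $\cN''\subsetneq\cN\subset\cN'$. Its saturation with respect to $\C[u]$ is a subconnection of $\cN'$ not contained in $\cZ$, so it equals $\cN'$. Thus $\cN'/\cN$ is a finitely generated $\C[u]\otimes R$-module whose annihilator in $\C[u]$ is non-zero. This annihilator is invariant under $u\mapsto u+1$, so it is all of $\C[u]$. Hence $\cN=\cN'$.

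Let $\jmath:\C^*\times\TT\to\C P^1\times\TT$ be the inclusion. We claim that $\jmath_*\cS$ is also simple. It has no non-zero submodule supported on $\{0,\infty\}\times\TT$, so it suffices to exclude quotients supported there. The sections over $\C\times\TT$ of a quotient supported on $\{0\}\times\TT$ form a quotient of $\cS$. They are finitely generated over $\C[u]\otimes R$, and $x$ acts on them locally nilpotently. Since $x$ normalizes $\C[u]\otimes R$, some power of $x$ acts by zero. But $x$ acts surjectively, so the quotient vanishes. The same argument with $x^{-1}$ applies at $\infty$.

The direct image of $\jmath_*\cS$ under the projection $\C P^1\times\TT\to\TT$ is computed by the relative de Rham complex $x\partial_x:\cS\to\cS$. Its top cohomology is $\cS/u\cS=\cV$, with the connection $\nabla$. By Theorem \ref{thmKash}, $\cV$ is semisimple. \qed

\subsection{Proof of Proposition \ref{propSees}}
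Put $B'=B(\cN')$ and $B''=B(\cN'')$. Since $\cN''\subset\cZ$ and $\cN'=\cZ^\perp$, we have
\begin{equation}\label{eqOrth}
\ev(B'')=0\qquad\text{and}\qquad(B',B'')=0 .
\end{equation}

\medskip\noindent\emph{Proof of (1).}
Let $\cN$ be either $\cM$ or $\cN'$. For an integer $j\le0$, let $o_j(\cN)$ be the least order of vanishing at $u=j$ of a coefficient of an element of $\varphi(\cN)$. By Lemma \ref{lemPhi}(1) and $\varphi(\cN)\ne0$, this is a non-negative integer. Since $\Sh\cN=\cN$, Lemma \ref{lemPhi}(2) gives
\[
o_{j-1}(\cN)=\ord_{u=j}(g)+o_j(\cN).
\]
The constant coefficient of $\varphi(1)$ is $1$, so $o_j(\cM)=0$ for all $j\le0$. Hence $\ord_{u=j}(g)=0$, and $o_j(\cN')$ does not depend on $j$. A non-zero rational function has only finitely many zeros, so $o_j(\cN')=0$ for $j\ll0$. We conclude that $o_0(\cN')=0$.

This says that for some $s\in\cN'$, some coefficient $\tilde b$ of $\Psi^{-1}s$ has $\ev(\tilde b)\ne0$ at $u=0$. The coefficient $\tilde b$ lies in $B'$. After rescaling, its reduction $b\in V'$ has $\rk b=1$. Reducing \eqref{eqOrth} modulo $u$ gives $\rk V''=0$ and $(b,V'')=0$. Since $(b,\pt)=\pm1$, we get $\pt\notin V''$.

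\medskip\noindent\emph{Proof of (2).}
Let $\tilde b\in B'$ be a lift of $b$, and suppose that $\alpha b\in V''$. Then
\[
\tilde\alpha\tilde b=y+uz\qquad\text{with }y\in B''\text{ and }z\in A_{(u)} .
\]
Both $\tilde\alpha$ and $y$ vanish at $p_0$, so $z$ does too. Expand everything in the completion of $A$ with respect to degree. The element $z$ has no term of degree zero, and $\tilde b=1+\cdots$. Therefore
\[
y=\tilde\alpha+(\text{terms of degree at least four}).
\]
For every $k\ge0$ we have $\tilde c^{\,k}y\in B'$, so $\int_M\tilde c^{\,k}y\,\iota(y)=0$ by \eqref{eqOrth}. The term of lowest degree in this identity is $-\int_M\tilde c^{\,k}\tilde\alpha^2=0$. This contradicts Lemma \ref{lemDegTwo}.

\medskip\noindent\emph{Proof of (3).}
The ring $A_{(u)}$ is local, so the element $\tilde b$ found in (1) is invertible. The space $E(\cN')$ contains $\tilde b$ and is stable under multiplication by $H^2_{S^1}(M)$. If the fixed set is detected in degree two, these classes generate $A_K$ over $K$. Hence $E(\cN')=A_K$. Thus $\cN'=\cM$ and $\cZ=0$, which gives $V'=H$ and $V''=0$. \qed

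\end{document}
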